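\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathfrak H}
\newcommand{\sE}{\mathcal E}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sO}{\mathcal O}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sR}{\mathcal R}
\newcommand{\sS}{\mathcal S}
\newcommand{\sT}{\mathcal T}
\newcommand{\pd}{\partial}
\newcommand{\Ig}{\mathrm{Ig}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator*{\av}{av}

\begin{document}

\title{Schottky forms of small weight}
\author{Claude}
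\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Siegel modular forms of weight $18g^3$ suffice to
distinguish Jacobians from all other indecomposable principally
polarized abelian $g$-folds over $\C$. In characteristic $2$ we find an
octic in the theta constants, the same in every genus, that solves the
weak Schottky problem for ordinary abelian varieties.
\end{abstract}

\keywords{curve, abelian variety, Siegel modular form, Schottky problem}

\maketitle

\section{Introduction}

Let $g\ge4$, let $\HH_g$ be the Siegel upper half-space and let
$A_g=\Gamma_g\backslash\HH_g$, with $\Gamma_g=Sp_{2g}(\Z)$, be the moduli
space of complex principally polarized abelian varieties (ppav's). Write
$J_g$ for the closure in $A_g$ of the set of Jacobians, and also for its
inverse image in $\HH_g$ or in a level cover. The indecomposable ppav's
in $J_g$ are exactly the Jacobians of smooth curves. By a
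\emph{Schottky form} we mean a scalar-valued Siegel modular form, for
some congruence subgroup, that vanishes on $J_g$.

Since $J_g$ is algebraic, it is cut out by Schottky forms of some weight.
Our first result is that, away from the products, a weight polynomial in
$g$ is enough.

\begin{theorem}\label{weight}
Let $k\ge18g^3$ be an integer. An indecomposable ppav with period matrix
$\tau$ is a Jacobian if and only if every Schottky form of weight $k$ for
Igusa's group $\Gamma_g(4,8)$ vanishes at $\tau$.
\end{theorem}

This is deduced from an estimate that is linear in $g$. A form has
\emph{multiplicity at least $m$} along $J_g$ if it vanishes to order at
least $m$ at every point of $J_g\subset\HH_g$.

\begin{theorem}\label{mult}
Suppose that $\tau$ is the period matrix of an indecomposable ppav that
is not a Jacobian. Then, for some $m\ge1$, there is a modular form for
$\Gamma_g$ of weight at most $35(g+2)m$ that has multiplicity at least
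$m$ along $J_g$ and does not vanish at $\tau$.
\end{theorem}

\begin{corollary}\label{count}
Consider a semi-abelian scheme over a smooth complex projective curve
that is generically a $g$-dimensional ppav, and let $d$ be the degree of
its Hodge bundle. If some fibre is an indecomposable ppav that is not a
Jacobian, then at most $35(g+2)d$ fibres lie in $J_g$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{mult} to that fibre. The form pulls back to a non-zero
section of a line bundle of degree at most $35(g+2)md$, and each fibre in
$J_g$ accounts for at least $m$ of its zeros.
\end{proof}

In genus $4$ the locus $J_4$ is the divisor of Schottky's form of weight
$8$ \cite{I2}. In higher genus the known equations are very much larger.
Van Geemen \cite{vG} and Donagi \cite{Do} proved that the Schottky--Jung
relations solve the \emph{weak} Schottky problem, which asks for equations
whose zero locus has $J_g$ as an irreducible component. Farkas, Grushevsky
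and Salvati Manni \cite{FGS} made this explicit, with polynomials of
degree $2^{3\cdot2^{g-4}+1}$ in the theta constants. Jacobians are
characterized exactly by the KP equation \cite{Sh}, \cite{AD}, by
trisecants \cite{K} and by the base locus of $\Gamma_{00}$ \cite{GS}, but
each of these criteria involves at least $g-1$ auxiliary unknowns.
Grushevsky \cite{G} eliminated the unknowns from the KP equation by an
effective Nullstellensatz, with multipliers of degree up to $4^{3g}$.
Little \cite{L} pointed out that Tschebotarew's work on translation
manifolds leads in principle to differential equations for $\theta$ with
no unknowns. We know of no earlier polynomial bound for the weight.

Codogni and Shepherd-Barron \cite{CS} raised the most optimistic form of
the question: is there a \emph{stable} Schottky form, that is, a sequence
of Schottky forms of fixed weight, one in each genus, that correspond
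under the Siegel operator? Their answer, for complex forms of level one,
is negative. (We make no use of this; see Remark \ref{last}.) Our second
result is that in characteristic $2$, with a level structure, the answer
is positive.

Put $V=\F_2^g$ and $e(n)=\exp(\pi i\,{}^tn\tau n/2)$. The theta constants
of the second order are
$$x_\sigma=\sum_{n\in\Z^g,\ n\equiv\sigma\ (2)}e(n)\qquad(\sigma\in V).$$
Pairing $n$ with $-n$ shows that $x_0\equiv1$ modulo $2$ and that
$y_\sigma=x_\sigma/2$ has integral coefficients when $\sigma\ne0$. Let
$\Ig_g$ be the moduli stack over $\overline\F_2$ of ordinary ppav's $A$
with an identification of the \'etale quotient of $A[2]$ with $V$. As we
recall in Section \ref{two}, each $y_\sigma$ has a well defined value at
every geometric point of $\Ig_g$.

Choose subspaces $K\subset H\subset V$, of codimensions $3$ and $1$ in
$V$, and a non-zero vector $c\in K$. Let $K_1,K_2,K_3$ be the non-trivial
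cosets of $K$ in $H$. For non-zero $\sigma\in H/c$ put
$z_\sigma=y_\sigma y_{\sigma+c}$, and define
\begin{align*}
S_{c,K,H}(y)={}&y_c^2
 \sum_{\substack{\sigma_i\in K_i\\ \sigma_1+\sigma_2+\sigma_3=c}}
 (y_{\sigma_1}y_{\sigma_2}y_{\sigma_3})^2
 +y_c\sum_{\substack{\sigma_i\in K_i/c\\ \sigma_1+\sigma_2+\sigma_3=0}}
 z_{\sigma_1}z_{\sigma_2}z_{\sigma_3}\\
&+\sum_{i<j}\ \sum_{\sigma\in K_i/c,\ \sigma'\in K_j/c}
 (z_\sigma z_{\sigma'})^2 .
\end{align*}
Multiplying the middle term by $x_0$, which changes nothing modulo $2$,
makes this an octic, and so a modular form of weight $4$. The Siegel
operator kills those $y_\sigma$ with $\sigma_g=1$. So if $c,K,H$ are
defined in terms of the first four coordinates, then these forms are
stable.

\begin{theorem}\label{octic}
Let $g\ge4$.
\begin{enumerate}
\item Every $S_{c,K,H}(y)$ vanishes on the Jacobian of every ordinary
curve of genus $g$ in characteristic $2$.
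\item Some $(g-2)(g-3)/2$ of them generate the ideal of the Jacobian locus
in $\Ig_g$ at its generic point. In particular, the closure of this locus
is an irreducible component of their common zero locus.
\end{enumerate}
\end{theorem}

Three things are left open. Theorem \ref{weight} says nothing about
products, where its proof degenerates. The forms in that theorem come from
an $L^2$ existence theorem, and we do not know whether the exponent $3$
can be lowered. Finally, we do not know whether the octics of Theorem
\ref{octic} have further components in their zero locus.

Theorems \ref{mult} and \ref{weight} are proved in Sections \ref{support}
and \ref{high}. Section \ref{two} is independent of these.

\section{The support function of a theta divisor}\label{support}

In this section we eliminate the unknowns from the KP equation without
taking a resultant. The principle is that homogeneous polynomials must
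have a common non-trivial zero if, regarded as differential operators,
they all annihilate a function that is not a polynomial. The theta divisor
supplies such a function.

Let $A=T/\Lambda$ be an indecomposable ppav, where $T=\C^g$, and put
$E=T^\vee$. Let $\theta$ be Riemann's theta function and $\Theta$ its
divisor. Subscripts on $\theta$ denote derivatives. We use the following
form of Novikov's conjecture.

\begin{theorem}\label{KP}
Consider the equation, in $U,V,W\in T$ and $d\in\C$,
\begin{equation}\label{hirota}
\theta\theta_{UUUU}-4\theta_U\theta_{UUU}+3\theta_{UU}^2
+3(\theta\theta_{VV}-\theta_V^2)
-4(\theta\theta_{UW}-\theta_U\theta_W)=d\theta^2 .
\end{equation}
\begin{enumerate}
\item \textup{(\cite[Chapter IIIb]{M})} If $A$ is the Jacobian of $C$, then
every $U$ in the cone over the canonical image of $C$ is part of a
solution.
\item \textup{(\cite{Sh}, \cite{AD})} If there is a solution with $U\ne0$,
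then $A$ is a Jacobian.
\end{enumerate}
\end{theorem}

Consider the bordered Hessian (see \cite{dJ})
$$\Delta=\det\begin{pmatrix}\theta_{ij}&\theta_i\\ \theta_j&0\end{pmatrix}.$$
The open subset of $\Theta$ where $\Delta\ne0$ is the set of smooth points
at which the Gauss map is \'etale. It is dense, because $\Theta$ is
integral and its Gauss map is dominant \cite[4.4]{BL}. Let $X$ be the
conormal bundle of this open set, with the zero section removed. So $X$ is
a connected manifold whose points are pairs $x=(z,h)$, where
$h=t\,d\theta(z)\in E$ and $t\in\C^*$. On $X$ we have
$$dh_i=t\sum_j\theta_{ij}\,dz_j+\theta_i\,dt,\qquad 0=\sum_j\theta_j\,dz_j .$$
This linear system has determinant $t^{g-1}\Delta$. Hence $h:X\to E$ is
\'etale, and every $a\in E$ lifts to a vector field $\pd_a$ on $X$. By
Cramer's rule,
\begin{equation}\label{cramer}
\text{the coefficients of $\Delta\cdot\pd_a$ are polynomials in $t^{\pm1}$
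and the derivatives of $\theta$.}
\end{equation}
The $\pd_a$ commute, so a polynomial $G$ on $T$, that is, an element of
$\operatorname{Sym}E$, defines a differential operator $G(\pd)$ on $X$.

We need two functions on $X$. The first is the \emph{support function}
$$f=h(z).$$
It is defined locally, up to a linear function of $h$, so its derivatives
of order at least $2$ are defined globally. Since $h(dz)=0$, we have
$\pd_af=a(z)$.

The second depends on a vector $U\in T$:
$$\kappa(U)=t^2\big(3\theta_{UU}^2-4\theta_U\theta_{UUU}\big)
=\frac{t^2}{2}\,\frac{d^4}{ds^4}\Big|_{s=0}\theta(z+sU)\theta(z-sU).$$
Suppose that $\theta$ is multiplied by $\exp Q$, where $Q$ is a polynomial
of degree at most $2$ with quadratic part $Q_2$. The last expression shows
that, for fixed $(z,h)$,
\begin{equation}\label{gauge}
\kappa(U)\quad\text{is replaced by}\quad\kappa(U)-24\,Q_2(U)h(U)^2 .
\end{equation}
In particular, $\kappa(U)$ is single-valued on $X$.

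For $x'\in X$ and triples $a=(a_i)$, $b=(b_j)$ of elements of $E$, define
homogeneous polynomials in $U$, of degrees $4$ and $10$, by
\begin{align*}
G_{x',a}(U)&=\big(\pd_{a_1}\pd_{a_2}\pd_{a_3}\kappa(U)\big)(x'),\\
G_{x',a,b}(U)&=\det\begin{pmatrix}
\big(\pd_{a_i}\pd_{b_j}\kappa(U)\big)(x')&a_i(U)\\ b_j(U)&0
\end{pmatrix}_{1\le i,j\le3}.
\end{align*}
They are linear in each $a_i$ and each $b_j$, and the substitution
\eqref{gauge} does not change them. Let $\mathfrak a$ be the ideal that
they generate.

\begin{lemma}\label{ideal}
A non-zero vector $U$ is a zero of $\mathfrak a$ if and only if it is part
of a solution of \eqref{hirota}.
\end{lemma}

\begin{proof}
The left side of \eqref{hirota} is a section of $\sO(2\Theta)$. Since
$h^0(\sO(\Theta))=1$, it is a multiple of $\theta^2$ exactly when it
vanishes on $\Theta$, that is, when
\begin{equation}\label{ondivisor}
\kappa(U)=3h(V)^2-4h(U)h(W)\quad\text{on }X.
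\end{equation}
Such $V$ and $W$ exist if and only if $\kappa(U)$ is a quadratic form in
$h$ whose restriction to the hyperplane $U^\perp\subset E$ has rank at
most $1$.

Now $\kappa(U)$ is homogeneous of degree $2$ in $h$ and $X$ is connected.
So $\kappa(U)$ is a quadratic form in $h$ exactly when all the
$G_{x',a}(U)$ vanish. Suppose that this is so. If
$a_1,a_2,b_1,b_2\in U^\perp$ and $a_3(U)=b_3(U)=1$, then $-G_{x',a,b}(U)$
is the corresponding $2\times2$ minor of the Hessian on $U^\perp$. So the
vanishing of the $G_{x',a,b}(U)$ gives the condition on the rank.
Conversely, if \eqref{ondivisor} holds, then row and column operations
remove the terms involving $W$ from the $4\times4$ matrix, and what is
left has rank at most $3$.
\end{proof}

The next lemma expresses the classical fact, going back to Lie and
Wirtinger (see \cite{L}), that the theta divisor of a Jacobian is a
translation manifold.

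\begin{lemma}\label{abel}
If $A$ is the Jacobian of $C$ and $G$ is a homogeneous polynomial of
degree $r\ge2$ that vanishes on the canonical image of $C$, then
$G(\pd)f=0$.
\end{lemma}

\begin{proof}
Write $\omega_a$ for the holomorphic $1$-form on $C$ given by $a\in E$.
Near a general point of $X$, Riemann's theorem gives
$$b(z)=\sum_{i=1}^{g-1}\int^{p_i(h)}\omega_b+\text{constant},$$
where the $p_i(h)$ are simple zeros of $\omega_h$. Differentiating the
equations $\omega_h(p_i(h))=0$ shows that
$\pd_a\pd_bf=-\sum_i\Res_{p_i}(\omega_a\omega_b/\omega_h)$. Regard these
residues as integrals over fixed contours and differentiate again:
$$\pd_{a_1}\cdots\pd_{a_r}f=(-1)^{r-1}(r-2)!\sum_i\Res_{p_i}
\frac{\omega_{a_1}\cdots\omega_{a_r}}{\omega_h^{r-1}} .$$
So $G(\pd)f$ depends only on the image of $G$ in $H^0(C,K_C^{\otimes r})$,
which is zero.
\end{proof}

\begin{proposition}\label{criterion}
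An indecomposable ppav is a Jacobian if and only if
$$\big(G_{x',a}(\pd)f\big)(x)=0\quad\text{and}\quad
\big(G_{x',a,b}(\pd)f\big)(x)=0$$
for all $x,x'\in X$ and all $a,b$.
\end{proposition}

\begin{proof}
For a Jacobian, combine Theorem \ref{KP}(1) with Lemmas \ref{ideal} and
\ref{abel}.

If $A$ is not a Jacobian, then $\mathfrak a$ has no zero except the
origin, by Theorem \ref{KP}(2) and Lemma \ref{ideal}. So it contains every
monomial of large degree. If $\mathfrak a$ annihilated $f$, then $f$ would
be locally a polynomial in $h$. Being homogeneous of degree $1$, it would
be linear. Then $a(z)=\pd_af$ would be locally constant for every $a$,
which is impossible since $\dim\Theta>0$.
\end{proof}

\section{Multiplicity and weight}\label{high}

Proposition \ref{criterion} gives equations that still depend on two
points of $\Theta$. We remove this dependence by taking a very large
determinant. Its weight is enormous, but so is its multiplicity along
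$J_g$, and only the ratio matters.

Let $\Gamma\subset\Gamma_g(4,8)$ be a congruence subgroup that is normal
in $\Gamma_g$, and put $Y=\Gamma\backslash\HH_g$. For $w\in\frac12\Z$ let
$\sL^w$ be the line bundle of modular forms of weight $w$; so $\sL$ is the
determinant of the Hodge bundle. The equation $\theta=0$ defines a divisor
$\sT$ in the universal abelian variety over $Y$. Put $\sM=\sO(\sT)$, so
that $\theta$ is a section of $\sM$. For $j\ge1$ let $\sE_j$ be the direct
image of $\sM^j$ on $Y$. For $j\ge2$ the direct image of $\sM^j|_\sT$ is
the vector bundle
$$\sQ_j=\sE_j/\theta\sE_{j-1},$$
of rank $\rho_j=j^g-(j-1)^g$, with fibres $H^0(\Theta,\sO(j\Theta))$.

\begin{lemma}\label{section}
Suppose that $\tau$ is indecomposable and not a Jacobian. Then there is a
section $P$ of $\sQ_n\otimes\sQ_{n'}\otimes\sL^w$ that vanishes on $J_g$
and not at $\tau$, where
$$(n,n',w)=(5g+2,\ 5g+4,\ 43/2)\quad\text{or}\quad(17g+8,\ 6g+6,\ 49).$$
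\end{lemma}

\begin{proof}
The gradients at $z=0$ of the theta functions with odd characteristics are
sections of the Hodge bundle twisted by $\sL^{1/2}$. They span every
fibre, because $|4\Theta|$ is very ample. Choose the $a_i$ and $b_j$ from
among them, and let $P$ be one of
$$\Delta(z)^5\Delta(z')^5\big(G_{x',a}(\pd)f\big)(x),\qquad
\Delta(z)^{17}\Delta(z')^6\big(G_{x',a,b}(\pd)f\big)(x),$$
evaluated at $x=(z,d\theta(z))$ and $x'=(z',d\theta(z'))$.

By \eqref{cramer}, an $r$th derivative of $\kappa(U)$ has denominator
$\Delta^{2r-1}$ and an $r$th derivative of $f$ has denominator
$\Delta^{2r-3}$. So $P$ is a polynomial in the $a_i$, the $b_j$ and the
derivatives of $\theta$ at $z$ and $z'$. In particular it is holomorphic
wherever $\theta(z)=\theta(z')=0$.

The space $\sT\times_Y\sT$ is flat over $Y$ with reduced fibres, so the
transformation law of $P$ can be read off on the dense open set where
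$\Delta(z)\Delta(z')\ne0$. Lattice translations and elements of $\Gamma$
change $z$ by an affine transformation and multiply $\theta$ by the
exponential of a polynomial of degree at most $2$. By \eqref{gauge}, the
two expressions in Proposition \ref{criterion} are therefore intrinsic
functions of $x,x',a,b$. They are homogeneous in $(h,h')$, of bidegrees
$(-3,-1)$ and $(-9,0)$. Finally, $\Delta$ is a section of
$\sM^{g+1}\otimes\sL^2$ on $\sT$: multiplying $\theta$ by a unit $u$
multiplies $\Delta|_\sT$ by $u^{g+1}$, and a linear change of $z$
contributes the square of its determinant.

So $P$ is a section of $(\sM^n\boxtimes\sM^{n'})\otimes\sL^w$ on
$\sT\times_Y\sT$, with $n,n',w$ as stated. This is the same thing as a
section of $\sQ_n\otimes\sQ_{n'}\otimes\sL^w$ on $Y$. By Proposition
\ref{criterion} every such $P$ vanishes at all Jacobians, and so on $J_g$,
while some $P$ is non-zero at $\tau$.
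\end{proof}

\begin{theorem}[= Theorem \ref{mult}]
If $\tau$ is indecomposable and not a Jacobian, then for some $m\ge1$
there is a form for $\Gamma_g$, non-zero at $\tau$, of weight at most
$35(g+2)m$ and of multiplicity at least $m$ along $J_g$.
\end{theorem}

\begin{proof}
Take $P$ as in Lemma \ref{section} and fix a large integer $l$.
Multiplication by $P$ is a homomorphism
$$\phi:\sS=\sQ_l\otimes\sQ_l\otimes\sL^{-w}\longrightarrow
\sQ=\sQ_{l+n}\otimes\sQ_{l+n'}$$
between bundles of ranks $m=\rho_l^2$ and $r=\rho_{l+n}\rho_{l+n'}$. It is
zero on $J_g$. It is injective on the fibre at $\tau$, because there
$\Theta\times\Theta$ is integral.

Put $\sE=\sE_{l+n}\otimes\sE_{l+n'}$ and let $\sK$ be the kernel of
$\sE\to\sQ$. Then $\bigwedge^m\phi$ gives a homomorphism
$$\Psi:\det\sK\otimes\det\sS\longrightarrow
\det\sK\otimes{\textstyle\bigwedge^m}\sQ\hookrightarrow
{\textstyle\bigwedge^{m+\rk\sK}}\sE .$$
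It is non-zero at $\tau$. Locally its entries are homogeneous of degree
$m$ in the entries of $\phi$, so it has multiplicity at least $m$ along
$J_g$.

By the theta transformation formula, for any given $j$ we can shrink
$\Gamma$ so that the standard basis of theta functions of order $j$
consists of sections of $\sM^j\otimes\sL^{(1-j)/2}$. Do this for the six
values of $j$ that enter into $\sS$ and $\sQ$. Then each of these $\sE_j$
is a direct sum of copies of $\sL^{(j-1)/2}$, and
$$\det\sQ_j\cong\sL^{\rho_j((j-1)/2+\epsilon_j)},\qquad
\epsilon_j=\frac{(j-1)^g}{2\rho_j}.$$
Hence $\sE$ is a sum of copies of $\sL^\mu$, where $\mu=l-1+(n+n')/2$,
while $\det\sK$ and $\det\sS$ are the powers of $\sL$ with exponents
$$\mu\rk\sK-r(\epsilon_{l+n}+\epsilon_{l+n'})\quad\text{and}\quad
m(l-1+2\epsilon_l-w).$$
So the components of $\Psi$ are scalar-valued modular forms of weight
$k_l$, where
$$\frac{k_l}{m}=\frac{n+n'}2+w
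+\frac rm(\epsilon_{l+n}+\epsilon_{l+n'})-2\epsilon_l .$$
Now $\epsilon_j=j/2g+\gamma+O(1/j)$ for a constant $\gamma$, and
$r/m=1+(g-1)(n+n')/l+O(1/l^2)$. Therefore
$$\lim_{l\to\infty}\frac{k_l}m=\Big(\frac32-\frac1{2g}\Big)(n+n')+w
<\frac32(23g+14)+49<35(g+2).$$
So, for large $l$, some component of $\Psi$ has the required properties,
except that it is a form for $\Gamma$.

Taking products does not increase the ratio of weight to multiplicity.
Square this component, to make its weight integral, and let $F$ be a
general linear combination of its translates under the finite group
$\Gamma_g/\Gamma$. Then $F$ is non-zero at every point of the orbit
$\Gamma_g\tau$. The product of the translates of $F$ is the form that we
want.
\end{proof}

It remains to exchange multiplicity for weight. The method is that of
Bombieri and Skoda \cite{Sk}; compare also \cite{ELS}. Put $N=g(g+1)/2$.

\begin{lemma}\label{exchange}
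Let $Z$ be a closed subvariety of pure codimension $c$ in
$Y=\Gamma_g(4,8)\backslash\HH_g$. Suppose that $F$ is a modular form on
$Y$ of weight at most $sm$, with multiplicity at least $m\ge1$ along $Z$,
and that $F(\tau)\ne0$. Then for every integer $k>cs+N/2+g+1$ there is a
form of weight $k$ on $Y$ that vanishes on $Z$ and not at $\tau$.
\end{lemma}

\begin{proof}
The variety $Y$ is smooth and quasi-projective, with $K_Y\cong\sL^{g+1}$.
Give $\sL$ the Petersson metric; its curvature is a K\"ahler form
$\Omega$. The theta constants, which have weight $1/2$, embed $Y$ in
projective space \cite{I1}. So there are forms $s_i$ of weight $1/2$ whose
only common zero is $\tau$. Put
$$\psi=\frac cm\log\|F\|^2+N\log\sum_i\|s_i\|^2 .$$
The singular metric $\|\cdot\|^2e^{-\psi}$ on $\sL^{k-g-1}$ has curvature
at least $(k-g-1-cs-N/2)\Omega$, which is a positive multiple of $\Omega$.

Let $v$ be a smooth section of $\sL^k=K_Y\otimes\sL^{k-g-1}$ that is
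holomorphic and non-zero near $\tau$ and has compact support in the set
where $F\ne0$. Then $\psi$ is bounded on the support of $\bar\pd v$. By
the $L^2$ existence theorem \cite{De}, on a dense affine open subset of
$Y$ there is a solution of $\bar\pd u=\bar\pd v$ with
$\int\|u\|^2e^{-\psi}<\infty$. Since $\psi$ is locally bounded above on
$Y$, the holomorphic section $v-u$ is locally square-integrable, and so
extends to $Y$. By Koecher's principle it is a modular form.

Near $\tau$ and near $Z$ the section $u$ is holomorphic. Near $\tau$ the
function $e^{-\psi}$ is at least a positive multiple of
$\operatorname{dist}(\cdot,\tau)^{-2N}$, and near a smooth point of $Z$ it
is at least a positive multiple of $\operatorname{dist}(\cdot,Z)^{-2c}$.
Neither of these is integrable. So $u$ vanishes at $\tau$ and on $Z$, and
$v-u$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weight}]
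Suppose that $\tau$ is indecomposable and not a Jacobian. By Theorem
\ref{mult}, Lemma \ref{exchange} applies with $Z=J_g$, $c=(g-2)(g-3)/2$
and $s=35(g+2)$. For $g\ge4$ we have
$$cs+\frac N2+g+1=\frac{35}2(g^2-4)(g-3)+\frac{(g+1)(g+4)}4<18g^3 .$$
So some Schottky form of weight $k$ is non-zero at $\tau$. The converse
holds by definition.
\end{proof}

\section{A stable Schottky form in characteristic two}\label{two}

The Schottky--Jung relations are linear relations among square roots of
products of theta constants. The large degree in \cite{FGS} comes from
removing the square roots. Here we choose the products so that their
square roots have $2$-adically convergent expansions. The octic
$S_{c,K,H}$ is the first term that survives. (For theta functions on
ordinary abelian varieties in characteristic $2$ see also \cite{LP}.)

Put $s_j=\exp(\pi i\tau_{jj}/2)$, $r_{jk}=\exp(\pi i\tau_{jk})$,
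$q_{jj}=s_j^4$ and $q_{jk}=r_{jk}^2$, where $j<k$. Then
$e(n)=\prod s_j^{n_j^2}\prod r_{jk}^{n_jn_k}$. We work in the rings
$$\sR_0=\Z[q_{jk}^{\pm1}][[q_{11},\dots,q_{gg}]]\ \subset\
\sR=\Z[r_{jk}^{\pm1}][[s_1,\dots,s_g]].$$
The first is the subring of the second that is fixed by the integral
translations of $\tau$.

We use the following facts from \cite[Chapter V]{FC}. The stack of ppav's
with an embedding of $\mu_{2^\nu}^g$ is smooth over $\Z_2$ and has
geometrically irreducible fibres. Mumford's family over
$\sR_0[1/\prod q_{jj}]$ defines $q$-expansions on it, and a modular form
with integral $q$-expansion extends over the special fibre. When $\nu=1$
the geometric special fibre is $\Ig_g$.

The series $y_\sigma(4\tau)x_0(\tau)^3$ lies in $\sR_0$. It is a modular
form of weight $2$ for the group of matrices
$\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ with
$C\equiv0\pmod{16}$ and $D\equiv1\pmod2$, with a character whose order and
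level are powers of $2$. The character disappears modulo $2$. Dividing by
the square of the Hasse invariant, we get a regular function $w_\sigma$ on
$\Ig_g$ whose $q$-expansion is $y_\sigma^4$. At a geometric point, the
value of $y_\sigma$ is by definition the unique fourth root of that of
$w_\sigma$. The group $GL(V)$ permutes these values in the obvious way,
and $S_{c,K,H}(w)=S_{c,K,H}(y)^4$ in characteristic $2$.

Until further notice take
$$c=(1,0,\dots,0),\qquad H=\{\sigma_4=0\},\qquad
K=\{\sigma_2=\sigma_3=\sigma_4=0\},$$
and write $S=S_{c,K,H}$. Identify $H$ and its dual $H^\vee$ with
$\{0,1\}^{g-1}$, and let $B\subset H^\vee$ be the annihilator of $K$; it
has order $4$. The theta constants with characteristics are
$$\theta[a,b](\tau)=\sum_{v\equiv a/2\ (1)}
\exp(\pi i\,{}^tv\tau v+\pi i\,{}^tvb).$$
We write $\av$ for an average. The first step is one of Riemann's
relations, for which we need the signs.

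\begin{lemma}\label{riemann}
In genus $g-1$,
$$\av_{b\in H^\vee}(-1)^{b(c)}\prod_{\beta\in B}\theta[0,b+\beta]
=\frac12\av_{b(c)=0}\ \prod_{\beta\in B}\theta[c,b+\beta].$$
\end{lemma}

\begin{proof}
Odd theta constants vanish, so the right side is the average over all $b$.
Expand the products, and collect the $j$th coordinates of the four
summation variables into a vector $v_j\in\mathbb R^B=\mathbb R^4$. Put
$\alpha_2=(0,1,0,1)$ and $\alpha_3=(0,0,1,1)$, and let $D_4$ be the
lattice of integer vectors with even sum. After averaging, each side is
$$\sum(-1)^{v_2\cdot\alpha_2+v_3\cdot\alpha_3}
\exp\Big(\pi i\sum_{j,k}\tau_{jk}\,v_j\cdot v_k\Big),$$
where $v_j\in D_4$ for $j\ne1$. On the left $v_1$ runs over
$(1,0,0,0)+D_4$, and on the right over $\frac12(1,-1,-1,1)+D_4$. The
reflection in the vector $(1,1,1,-1)$ preserves $D_4$, fixes $\alpha_2$
and $\alpha_3$ and exchanges these two cosets.
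\end{proof}

Call a family $u=(u_\sigma)_{0\ne\sigma\in H}$ in $\sR$ \emph{admissible}
if $\prod s_j^{\sigma_j}$ divides $u_\sigma$ for all $\sigma$ and
$u_c/s_1$ is a unit. For such a family, and $b\in H^\vee$, put
\begin{align*}
Q_{0,b}&=1+4\sum_{0\ne\sigma\in H}(-1)^{b(\sigma)}u_\sigma^2,\\
Q_{c,b}&=4u_c+8\sum_{0\ne\sigma\in H/c}(-1)^{b(\sigma)}u_\sigma u_{\sigma+c}
\qquad(\text{when }b(c)=0).
\end{align*}
Both $Q_{0,b}$ and $Q_{c,b}/4u_c$ are congruent to $1$ modulo the ideal
$(s_1,\dots,s_g)$. Let $R_{0,b}$ and $R_{c,b}$ be the square roots of
$\prod_{\beta\in B}Q_{0,b+\beta}$ and $\prod_{\beta\in B}Q_{c,b+\beta}$
whose leading terms are $1$ and $16u_c^2$. Define
$$\Xi(u)=\frac{u_c^2}{2^8}\Big(\av_b\,(-1)^{b(c)}R_{0,b}
-\frac12\av_{b(c)=0}R_{c,b}\Big).$$

\begin{lemma}\label{congruence}
If $u$ is admissible, then $\Xi(u)\in\sR$ and $\Xi(u)\equiv S(u)$ modulo
$2$.
\end{lemma}

\begin{proof}
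Let $\Pi$ be the product of the four expressions
$X_0\pm X_1\pm X_2\pm X_3$ with an even number of minus signs. Then
$\Pi=W^2(1+4\xi)$, where
$$W=X_0^2-X_1^2-X_2^2-X_3^2,\qquad
\xi=W^{-2}\Big(2X_0X_1X_2X_3-\sum_{1\le i<j\le3}X_i^2X_j^2\Big).$$
Since $(1+4\xi)^{1/2}\in1+2\xi+2\xi^2\Z[[\xi]]$, we have
$\Pi^{1/2}\equiv W+2W\xi$ modulo $2\xi^2$.

Put $K_0=K$. For $0\le i\le3$ define elements of the group rings $\sR[H]$
and $\sR[H/c]$ by
$$Y_i=\sum_{0\ne\sigma\in K_i}u_\sigma^2\,[\sigma],\qquad
Z_i=\sum_{0\ne\sigma\in K_i/c}\frac{u_\sigma u_{\sigma+c}}{u_c}\,[\sigma].$$
Their coefficients lie in $(s_1,\dots,s_g)$, so all the series below
converge. Each $b$ defines a character of the relevant group ring, and the
two averages in $\Xi$ extract the coefficients of $[c]$ and of $[0]$.

The element $R_{0,b}$ is the value at $b$ of $\Pi^{1/2}$, taken with
$X_0=1+4Y_0$ and $X_i=4Y_i$ for $i\ge1$. In this case
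$$\Pi^{1/2}\equiv W+2^8\,Y_1Y_2Y_3\pmod{2^9}.$$
The element $R_{c,b}/16u_c^2$ is the value at $b$ of $\Pi^{1/2}$, taken
with $X_0=1+2Z_0$ and $X_i=2Z_i$ for $i\ge1$. In this case
$$\Pi^{1/2}\equiv W+2^5\Big(Z_1Z_2Z_3+\sum_{1\le i<j\le3}Z_i^2Z_j^2\Big)
\pmod{2^6}.$$
The coefficient of $[c]$ in the first $W$ is
$$8u_c^2+32\sum_{0\ne\sigma\in H/c}\pm\,u_\sigma^2u_{\sigma+c}^2,$$
with the plus sign exactly when $\sigma\in K/c$. This is also $8u_c^2$
times the coefficient of $[0]$ in the second $W$. So these terms cancel,
and $\Xi(u)$ is integral. Modulo $2$ it is the sum of $u_c^2$ times the
coefficient of $[c]$ in $Y_1Y_2Y_3$ and $u_c^4$ times the coefficient of
$[0]$ in $Z_1Z_2Z_3+\sum Z_i^2Z_j^2$. Since squaring is additive modulo
$2$, this is $S(u)$.
\end{proof}

The addition formula
$\theta[a,b]^2=\sum_\sigma(-1)^{b(\sigma)}x_\sigma x_{\sigma+a}$ says that,
in genus $g-1$, we have $\theta[a,b]^2=x_0^2Q_{a,b}$ for $a=0,c$ and
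$u=y/x_0$. So the two lemmas give
\begin{equation}\label{lower}
S(y)\equiv0\pmod 2\qquad\text{when }s_4=0 .
\end{equation}

To bring in curves, consider Schottky groups whose $j$th generator has
fixed points $\zeta_j,\zeta_{-j}$ and small multiplier $t_j$. Ichikawa
\cite{Ic} showed that the multiplicative periods $\exp(2\pi i\tau_{jk})$
of the corresponding curves are given by universal series
$$p_{jk}\in\Z[\zeta_{\pm j},(\zeta_k-\zeta_l)^{-1}][[t_1,\dots,t_g]],$$
and that the same series give the periods of Mumford curves in every
characteristic. Here $p_{jj}$ is $t_j$ times a unit, and for $j\ne k$ the
constant term of $p_{jk}$ is the cross-ratio
$$\chi_{jk}=\frac{(\zeta_j-\zeta_k)(\zeta_{-j}-\zeta_{-k})}
{(\zeta_j-\zeta_{-k})(\zeta_{-j}-\zeta_k)} .$$
Modulo $2$, the $p_{jk}$ are the periods of a versal deformation of a
rational curve with $g$ nodes, and so of a generic curve of characteristic
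$2$.

\begin{proposition}\label{mumford}
Modulo $2$, the series $S(y)$ lies in $\sR_0$ and is killed by the
substitution $q_{jk}\mapsto p_{jk}$.
\end{proposition}

\begin{proof}
For $\sigma\in H$ put
$$x'_\sigma=\sum_{n\equiv\sigma\ (2)}(-1)^{n_4/2}e(n),$$
and for $\sigma\ne0$ put $u'_\sigma=x'_\sigma/2x'_0$. The family $u'$ is
admissible and $u'_\sigma\equiv y_\sigma$ modulo $2$. By Lemma
\ref{congruence} it is enough to prove both statements for $\Xi(u')$, in
characteristic zero.

Translation of $\tau$ by an integral symmetric matrix $M$ multiplies
$u'_\sigma$ by $i^{\,{}^t\sigma M\sigma}$. So it multiplies the
$u'^2_\sigma$ by a character $\chi$ of $H$, and the
$u'_\sigma u'_{\sigma+c}/u'_c$ by a character of $H/c$. It therefore
multiplies each of the two averages, and also $u_c'^2$, by $\chi(c)$.
Hence $\Xi(u')\in\sR_0$.

Now let $\tau$ be the period matrix of a complex curve uniformized as
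above. Let $\varpi$ be the period matrix of the Prym variety of the double
cover obtained by cutting along the fourth $A$-cycle, and let
$\delta=(0,0,0,1,0,\dots,0)$. The Schottky--Jung proportionalities
\cite{FR}, \cite{F} state that, for $a_4=b_4=0$,
$$\theta[a,b](\varpi)^2=\lambda\,\theta[a,b](\tau)\,\theta[a,b+\delta](\tau),$$
where $\lambda\ne0$ is independent of $a$ and $b$. Expand the product on
the right in terms of the sum and the difference of the two summation
variables. The terms in which these have odd fourth coordinate cancel in
pairs, and what remains is
$$\theta[a,b](\varpi)^2
=\lambda\sum_{\sigma\in H}(-1)^{b(\sigma)}x'_\sigma x'_{\sigma+a}
=\lambda\,x_0'^2\,Q_{a,b}(u')\qquad(a=0,c).$$
Therefore
\begin{equation}\label{signs}
\prod_{\beta\in B}\theta[a,b+\beta](\varpi)=\pm\lambda^2x_0'^4R_{a,b}(u').
\end{equation}

To find the signs, let all the $t_j$ tend to $0$. The double cover tends
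to the union of two copies of a rational curve with $g-1$ nodes, joined at
two points. The normalized Prym differentials tend to the normalized
differentials of that rational curve \cite[Chapter III]{F}. So the
off-diagonal entries of $\varpi$ stay bounded, while
$\operatorname{Im}\varpi_{jj}\to\infty$. It follows that
$\theta[a,b](\varpi)/\theta[a,0](\varpi)\to1$ for $a=0,c$ and $b(a)=0$.
The left side of \eqref{signs} is then asymptotic to
$\theta[a,0](\varpi)^4=\lambda^2x_0'^4Q_{a,0}^2$, and so every sign is $+$.

Lemma \ref{riemann}, applied to $\varpi$, now shows that $\Xi(u')$
vanishes at $\tau$ whenever the $t_j$ are small. So the power series
obtained by the substitution $q_{jk}\mapsto p_{jk}$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{octic}]
By Proposition \ref{mumford}, the $q$-expansion of the function $S(w)$ is
a fourth power in $\sR_0/2$. A function on $\Ig_g$ whose $q$-expansion is
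a square has zero differential, and so is a square. Applying this twice
shows that $S(y)$ is itself a regular function on $\Ig_g$.

By Ekedahl's theorem \cite{E}, the monodromy group of the $2$-torsion
points over the moduli space of ordinary curves is the whole of $GL(V)$.
So the Jacobian locus in $\Ig_g$ is irreducible. Proposition \ref{mumford}
says that $S(y)$ vanishes at its generic point. Since $GL(V)$ acts
transitively on the triples $(c,K,H)$, this proves (1).

For (2) we compute leading terms, as is done near the diagonal in
\cite{FGS}. All the calculations are modulo $2$.

In every monomial of $S$, each of the coordinates
$\sigma_1,\sigma_2,\sigma_3$ is non-zero on at least four of the indices,
counted with multiplicity. So $S(y)$ is divisible by $q_{11}q_{22}q_{33}$.
By \eqref{lower} it is also divisible by $q_{44}$. Thus
$$S(y)=q_{11}q_{22}q_{33}q_{44}\,(P+\cdots),$$
where $P$ is a Laurent polynomial in the off-diagonal $q_{jk}$ and the
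dots lie in the ideal $(q_{11},\dots,q_{gg})$. To compute $P$ we may set
$s_l=0$ for $l>4$, that is, we may suppose that $g=4$.

Then $H=\F_2^3$, and $S(y)$ is the sum of
$\prod_{0\ne\sigma\in H}y_\sigma$ and a square. The square contributes
nothing to the coefficient of $q_{44}$. The lowest terms of the
coefficients of $1$ and of $q_{44}$ in $y_\sigma$ are
$\prod s_j^{\sigma_j}$ times
$$\eta_\sigma=\sum_{\{\pm n\}}\ \prod_{j<k\le3}r_{jk}^{n_jn_k}
\qquad\text{and}\qquad
\vartheta_\sigma=\sum_n\ \prod_{j<k\le3}r_{jk}^{n_jn_k}
\prod_{j\le3}q_{j4}^{n_j},$$
where $n$ runs over the vectors in $\{0,\pm1\}^3$ that are congruent to
$\sigma$. Hence
$$P=\sum_\sigma\vartheta_\sigma\prod_{\sigma'\ne\sigma}\eta_{\sigma'}
=P_+q_{34}+P_0+P_-q_{34}^{-1},$$
where $P_\pm$ and $P_0$ do not involve $q_{34}$. Label each $\sigma$ by
its support, and put $d_j=q_{12}+q_{1j}+q_{2j}+q_{12}q_{1j}q_{2j}$. Then
$$\eta_j=1,\qquad\eta_{jk}=\frac{1+q_{jk}}{r_{jk}},\qquad
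\eta_{123}=\frac{d_3}{r_{12}r_{13}r_{23}},$$
$$\eta_{12}(\vartheta_1+\vartheta_2)+\vartheta_{12}
=\frac{(1+q_{14})(1+q_{24})\,d_4}{r_{12}q_{14}q_{24}} .$$
The term $P_0$ comes from the three $\sigma$ with $\sigma_3=0$, so that
$$P_0=\frac{(1+q_{13})(1+q_{23})(1+q_{14})(1+q_{24})\,d_3d_4}
{q_{12}q_{13}q_{23}q_{14}q_{24}} .$$

For $j>2$ the cross-ratios $\chi_{12},\chi_{1j},\chi_{2j}$ are
algebraically independent. Indeed, put $(\zeta_1,\zeta_{-1})=(0,\infty)$.
The first two become $\zeta_2/\zeta_{-2}$ and $\zeta_j/\zeta_{-j}$, while
the third varies when $(\zeta_j,\zeta_{-j})$ is rescaled. So $P_0\ne0$ at
$q_{jk}=\chi_{jk}$. On the other hand $P=0$ there, by Proposition
\ref{mumford}. At that point, therefore,
$$q_{34}\frac{\pd P}{\pd q_{34}}=P_+q_{34}+P_-q_{34}^{-1}=P_0\ne0 .$$

For $3\le j<k\le g$ let $S_{jk}$ be obtained from $S(y)$ by using the
coordinates $1,2,j,k$ in place of $1,2,3,4$. Among the variables
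$q_{j'k'}$ with $3\le j'<k'\le g$, its leading coefficient involves only
$q_{jk}$. Consider the square matrix $(\pd S_{jk}/\pd q_{j'k'})$ and
substitute $q\mapsto p$. After its rows are divided by
$p_{11}p_{22}p_{jj}p_{kk}$, its value at $t=0$ is diagonal, with non-zero
diagonal entries. So its determinant is not zero.

Let $\mathfrak m$ be the maximal ideal of the local ring of $\Ig_g$ at the
generic point of the Jacobian locus. We have shown that the $S_{jk}$ are
linearly independent in $\mathfrak m/\mathfrak m^2$. The local ring is
regular, of dimension $g(g+1)/2-(3g-3)=(g-2)(g-3)/2$. This is the number
of the $S_{jk}$, so they generate $\mathfrak m$.
\end{proof}

\begin{remark}\label{last}
Over $\C$, the series $\Xi(u')$ is not a modular form, but it converges
when the $q_{jj}$ are small. There it vanishes on Jacobians in every
genus, is compatible with the Siegel operator and, by the last
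calculation, has multiplicity exactly $1$. So a first-order degeneration
does not by itself raise the multiplicity along $J_g$, as the argument of
\cite[\S3]{CS} would imply. The reason is that, in the notation used
there, $\gamma_1$ is up to sign the inverse square of the prime form. It
scales in the same way as $A$ under a change of local coordinates, and the
two terms of $A+\gamma_1B$ can cancel.
\end{remark}

\end{document}
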